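\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\bA}{\mathbf A}
\newcommand{\bC}{\mathbf C}

\begin{document}
\title[Multi-speed systems with one boundary channel]{Controllability and Stability Results for Multi-speed Diffusive and Piezoelectric Systems in Domains of Arbitrary Shape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study two systems in which fields with different speeds share one scalar boundary channel: (i) coupled heat equations with distinct diffusion coefficients, and (ii) a magnetizable piezoelectric body embedded in a damped elastic body. In one dimension, such systems are governed by the arithmetic of the ratios of the speeds. For (i), we prove that in every smooth bounded domain of dimension at most three, and for almost all diffusion coefficients, one scalar control on an arbitrary open part of the boundary drives any number of equations to zero in any time. The coupling may be any strictly triangular matrix satisfying Kalman's rank condition. Earlier results with distinct coefficients required an interval or a product domain. The exceptional null set cannot be removed. For (ii), we prove polynomial energy decay for almost every ratio of speeds, in every dimension. The main tool is an estimate for Gram determinants averaged over the speeds, which replaces the moment method.
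\end{abstract}
\maketitle

\section{Introduction}

Piezoelectric materials turn strain into charge and charge into strain, so they serve as both sensors and actuators. When magnetic effects are kept, the displacement $v$ and the charge $p$ obey a coupled wave system \cite{MO}. In $n$ space dimensions it reads
\begin{equation}\label{piezo}
\mathsf Mw_{tt}=\mathsf K\Delta w,\qquad w=\binom vp,\quad
\mathsf M=\begin{pmatrix}\rho&0\\0&\mu\end{pmatrix},\quad
\mathsf K=\begin{pmatrix}\alpha&-\gamma\beta\\-\gamma\beta&\beta\end{pmatrix},
\end{equation}
with positive constants and $\alpha>\gamma^2\beta$. Let $\sigma_+^2>\sigma_-^2$ be the eigenvalues of $\mathsf K^{-1}\mathsf M$. The system carries two families of waves, with speeds $1/\sigma_\pm$. A single boundary device sees only one combination of them, so they may cancel.

For a beam with one boundary feedback, stability therefore depends on the arithmetic of $\sigma_+/\sigma_-$ \cite{MO}. Akil, Nicaise, \"Ozer and R\'egnier \cite{ANOR} found the same dependence for a piezoelectric beam attached to a damped elastic beam. They obtained exponential decay for rational ratios of mixed parity, and polynomial decay for ratios of finite irrationality measure. Their proof integrates an ordinary differential system explicitly. A rectangle with interior damping is treated in \cite{AR}. This raises a basic question: in a body of arbitrary shape, is one scalar channel still enough for almost all speeds?

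The same question is a long-standing one in the control of diffusions. Let $\Omega\subset\R^n$ be a bounded connected open set with smooth boundary, and let $\Gamma_0\subset\partial\Omega$ be nonempty and relatively open. Our first system is
\begin{equation}\label{D}\tag{D}
\left\{\begin{array}{ll}
y_t-\mathsf D\Delta y=\mathsf Ay,&\text{in }(0,T)\times\Omega,\\
y=\mathsf b\,u\,1_{\Gamma_0},&\text{on }(0,T)\times\partial\Omega,\\
y(0)=y_0.
\end{array}\right.
\end{equation}
Here $y$ has $q\ge2$ components, $\mathsf D=\operatorname{diag}(d_1,\dots,d_q)$ with $d_j>0$, $\mathsf A\in\R^{q\times q}$, $\mathsf b\in\R^q$, and the control $u$ is scalar. The overdamped version of \eqref{piezo} has this form (Section \ref{S4}).

A single heat equation is null controllable in any time \cite{FI,LR}. For systems with interior controls, a Kalman rank condition is necessary and sufficient \cite{ABDG}. Boundary control is different. On an interval with $q=2$, approximate controllability requires $\sqrt{d_1/d_2}\notin\mathbb Q$ \cite{FGT}. The minimal time of null controllability vanishes for almost every ratio, but takes every value in $[0,\infty]$ \cite{ABGT}. These results use the moment method, which needs the reciprocals of the eigenvalues to be summable, and hence $n=1$.

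Boundary control for $n\ge2$ is among the open problems of the survey \cite{survey}. For equal diffusion coefficients there are results on cylinders \cite{BBGO} and under geometric control conditions \cite{AL}. For distinct coefficients, Boyer and Olive \cite{BO} treated a rectangle controlled from two non-parallel sides. The moment method has also been extended to tensorized operators on cylinders \cite{ABGMT}. To our knowledge, no null controllability result with distinct coefficients and one boundary control is available in a general domain.

Our second system is a multi-dimensional Elastic-Piezoelectric-Elastic design, damped only in the elastic part. Its one-dimensional version is proposed as a problem in \cite{ANOR}. Let $\overline\Omega$ lie in a smooth bounded domain $\mathcal O$, put $\Omega_e=\mathcal O\setminus\overline\Omega$, and consider
\begin{equation}\label{EP}\tag{E/P}
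\left\{\begin{array}{ll}
\mathsf Mw_{tt}=\mathsf K\Delta w,&\text{in }\Omega,\\
y_{tt}-c_e\Delta y+a(x)y_t=0,&\text{in }\Omega_e,\\
v=y,\quad \mathsf K\partial_\nu w=(c_e\partial_\nu y,0)^\top,&\text{on }\partial\Omega,\\
y=0,&\text{on }\partial\mathcal O,
\end{array}\right.
\end{equation}
where $c_e>0$, $a\in L^\infty(\Omega_e)$ and $a\ge a_0>0$.

\subsection{Our Contributions and Main Results}
The Kalman condition for \eqref{D} requires, for every Dirichlet eigenvalue $\lambda$ of $-\Delta$, that
\begin{equation}\label{Kal}\tag{Kal}
\operatorname{rank}\big[\mathsf{Db},\ (\lambda\mathsf D-\mathsf A)\mathsf{Db},\ \dots,\ (\lambda\mathsf D-\mathsf A)^{q-1}\mathsf{Db}\big]=q.
\end{equation}
For distinct $d_j$, it holds if $\mathsf A=0$ and no entry of $\mathsf b$ vanishes. It also holds for the cascade system, in which $\mathsf b=(1,0,\dots,0)^\top$ and the nonzero entries of $\mathsf A$ are exactly the subdiagonal ones. Put
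\[
\kappa_n=\frac{3n+4}{10-3n},\qquad\text{so that}\quad\kappa_1=1,\quad\kappa_2=\tfrac52,\quad\kappa_3=13 .
\]
The following is the main result of the paper.

\begin{theorem}\label{T1}
Let $n\le3$. There is a cone $\mathcal N\subset(0,\infty)^q$ of Lebesgue measure zero, depending only on $\Omega$, $\Gamma_0$ and $q$, with the following property. Let $(d_1,\dots,d_q)\notin\mathcal N$, let $\mathsf A$ be strictly triangular, and assume \eqref{Kal}. Then, for every $T>0$ and $y_0\in H^{-1}(\Omega)^q$, some $u\in L^2((0,T)\times\Gamma_0)$ drives \eqref{D} to $y(T)=0$. For each $\kappa>\kappa_n$, the control can be chosen with
\[
\|u\|_{L^2}\le Ce^{C/T^\kappa}\|y_0\|_{H^{-1}},
\]
where $C$ is independent of $T$ and $y_0$. If \eqref{Kal} fails, then \eqref{D} is not null controllable in any time.
\end{theorem}

No geometric condition is imposed on $\Omega$ or $\Gamma_0$. For $q=2$, the excluded ratios $d_1/d_2$ form a null set. In a ball, this set contains a dense $G_\delta$ (Proposition \ref{ball}).

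Theorem \ref{T1} follows from an abstract statement. For $1\le j\le q$, let $A_j$ be a positive definite self-adjoint operator with compact resolvent in a complex Hilbert space $H_j$. Let $\mathcal C_j\in\mathcal L(D(A_j),Y)$, where the Hilbert space $Y$ is the same for all $j$. Assume that, for some $c_0>0$ and $n\in\{1,2,3\}$:
\begin{enumerate}
\item[(H1)] $A_j$ has at most $c_0\Lambda^{n/2}$ eigenvalues in $(0,\Lambda]$, counted with multiplicity;
\item[(H2)] $\|e^{-TA_j}x\|\le c_0e^{c_0/T}\|\mathcal C_je^{-tA_j}x\|_{L^2(0,T;Y)}$ for $0<T\le1$ and $x\in D(A_j)$.
\end{enumerate}

\begin{theorem}\label{T2}
Assume {\rm(H1)} and {\rm(H2)}. For almost every $d\in(0,\infty)^q$ and every $\kappa>\kappa_n$, there is $C$ such that, for $0<T\le1$ and $x_j\in D(A_j)$,
\begin{equation}\label{sim}
\sum_j\|e^{-Td_jA_j}x_j\|\le Ce^{C/T^\kappa}\Big\|\sum_j\mathcal C_je^{-td_jA_j}x_j\Big\|_{L^2(0,T;Y)} .
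\end{equation}
\end{theorem}

The stability problem is much simpler, and can be treated in every dimension.

\begin{theorem}\label{T3}
Let $n\ge1$. If $\sigma_+/\sigma_-$ lies outside a null set depending only on $\Omega$, then for every $\varepsilon>0$ the semigroup of \eqref{EP}, defined in Section \ref{S3}, satisfies
\[
\|e^{t\mathcal A}U_0\|^2\le C\,t^{-\frac1{2n+1}+\varepsilon}\|U_0\|^2_{D(\mathcal A)},\qquad t\ge1 .
\]
\end{theorem}

\begin{table}[h]
\begin{tabular}{|c|c|c|c|}\hline
System&Dimension&Action&Result for almost all speeds\\\hline
\eqref{D}&$n\le3$&one control on any $\Gamma_0$&null controllable in any time\\\hline
\eqref{EP}&any $n$&damping in the elastic part&polynomial decay\\\hline
\end{tabular}
\caption{Summary of the results.}
\end{table}

Theorem \ref{T3} needs only a polynomial gap between two spectra. Such a gap does not give Theorem \ref{T1}. Separating the $\Lambda^{n/2}$ modes below frequency $\Lambda$ one at a time costs about $\exp(\Lambda^{n/2})$, while dissipation gains only $e^{-T\Lambda}$.

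We proceed instead as follows. In the variable $\log\lambda$, a change of $d_j$ is a translation, so it multiplies the unitary operator $A_j^{i\eta}$ by a phase. The logarithm of a suitable Gram determinant is subharmonic in that phase, and hence is rarely very negative. On the other hand, one almost invisible state produces many others by time translation, and together they would make the determinant very small. To reach $n=3$, we also adapt the norm on the observation space.

Several ingredients are borrowed. The use of subharmonicity in a phase goes back to Herman \cite{He}. Lemma \ref{L1}(c) is the prediction-error filter of multivariate linear prediction \cite{Wh}. Lemma \ref{L3} is modelled on radial isotropic position \cite{Fo}. The filter in Lemma \ref{L7} is that of the Post--Widder formula. The last step is the method of Lebeau and Robbiano \cite{LR} in Miller's form \cite{Mi}.

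Section \ref{S2} proves Theorems \ref{T1} and \ref{T2}, and Section \ref{S3} proves Theorem \ref{T3}. Section \ref{S4} discusses the exceptional set and two mechanical examples.

\section{Controllability results for the system \eqref{D}}\label{S2}

\subsection{Well-Posedness and Duality}
For $y_0\in H^{-1}(\Omega)^q$ and $u\in L^2((0,T)\times\Gamma_0)$, system \eqref{D} has a unique transposition solution in $C([0,T];H^{-1}(\Omega)^q)$. Null controllability with cost $C_T$ is equivalent to
\begin{equation}\label{dual}
\|z(T)\|_{H^1_0}\le C_T\|\mathsf b^\top\mathsf D\,\partial_\nu z\|_{L^2((0,T)\times\Gamma_0)}
\end{equation}
for the solutions of $z_t-\mathsf D\Delta z=\mathsf A^\top z$ with $z|_{\partial\Omega}=0$ and $z(0)\in H_0^1(\Omega)^q$; see \cite{survey,FGT}.

Let $A$ be the Dirichlet realization of $-\Delta$ in $L^2(\Omega)$, and let $\mathcal Cx=\partial_\nu x|_{\Gamma_0}\in L^2(\Gamma_0)$. This pair satisfies (H1) by Weyl's law. It also satisfies (H2). Indeed, on a smooth bounded domain, the heat equation with $L^2$ data is null controllable from any open subset with cost $Ce^{C/T}$ \cite{FI,FZ}. Enlarge $\Omega$ across $\Gamma_0$, control from the added part, and take the trace on $\partial\Omega$. This gives a boundary control with a cost of the same form, and (H2) follows by duality.

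\subsection{A Finite-Dimensional Observability Estimate}
We equip $\T=\{|\zeta|=1\}$ and its powers with normalized Haar measure. In this subsection all spaces are finite-dimensional Hilbert spaces, $t$ is an integer, and $c$ denotes constants depending only on $q$.

\begin{proposition}\label{P}
There is a constant $c_q$ with the following property. Let $U_j$ be unitary on $X_j$, with $\dim X_j\le N$, and let $C_j:X_j\to Y$ be contractions such that
\begin{equation}\label{one}
\sum_{t=0}^{k-1}\|C_jU_j^tx\|^2\ge e^{-k}\|x\|^2,\qquad x\in X_j,\quad1\le j\le q.
\end{equation}
Let $m$ be an integer with $c_qk\le m\le k^2$. Then, for all $\zeta\in\T^q$ outside a set of measure at most $c_q(Nk^{4/3}m^{-7/3}+m^{-1})$, and for all $x_j\in X_j$,
\[
\max_j\|x_j\|\le(Nm)^{c_qm}\max_{0\le t\le2qm}\|g_t\|,\qquad\text{where}\quad g_t=\sum_j\zeta_j^tC_jU_j^tx_j .
\]
\end{proposition}

The proof requires five lemmas. For a unitary $U$ on $X$, a map $C:X\to Y$, and an invertible contraction $R$ on $Y$, put
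\[
G_t(U,C)=\sum_{s=0}^{t-1}U^{-s}C^*CU^s,\qquad h_t(U,C)=\log\det G_t(U,C),\qquad\ell(R)=-\log\det R^*R\ge0 .
\]

\begin{lemma}\label{L1}
Suppose that $G_k(U,C)>0$, and write $h_t=h_t(U,C)$.
\begin{enumerate}
\item[(a)] For every isometry $J$ into $X$ and every invertible contraction $R$,
\[
\log\det J^*G_k(U,RC)J\ge\log\det J^*G_k(U,C)J-k\ell(R).
\]
\item[(b)] The increments $h_{t+1}-h_t$ are nonincreasing for $t\ge k$. In particular, $h_{t+1}-h_t\le(h_t-h_k)/(t-k)$ for $t>k$.
\item[(c)] For $r\ge k$, there are operators $Q_0,\dots,Q_r$ on $Y$, with $Q_0$ invertible, such that
\[
\sum_sQ_sQ_s^*=I,\qquad\sum_sQ_sCU^s=0,\qquad\ell(Q_0)=h_{r+1}-h_r .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Write the injective map $(CU^sJ)_{0\le s<k}$ into $Y^k$ in polar form $J'S$, with $J'$ an isometry. The ratio of the two determinants is $\det J'^*\mathcal RJ'$, where $\mathcal R=\operatorname{diag}(R^*R,\dots,R^*R)\le I$. By interlacing, this is at least $\det\mathcal R=e^{-k\ell(R)}$.

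(b) Since $G_{t+1}=C^*C+U^*G_tU$, we have
\begin{equation}\label{incr}
h_{t+1}-h_t=\log\det\big(I+CU^*G_t^{-1}UC^*\big).
\end{equation}
The right side is nonincreasing because $G_t$ is nondecreasing.

(c) Let $O=(CU^s)_{1\le s\le r}$ and $P=C(O^*O)^{-1}O^*$. Then $PO=C$ and $PP^*=CU^*G_r^{-1}UC^*$. Take $(Q_0,\dots,Q_r)=(I+PP^*)^{-1/2}(I,-P)$ and use \eqref{incr}.
\end{proof}

\begin{lemma}\label{L2}
Let $\sum_{s=0}^rQ_sQ_s^*=I$. For any pair $(U,B)$, put $B(z)=\sum_sz^sQ_sBU^s$. Then
\[
\int_\T h_t(U,B(z))\,dz\ge h_t(U,Q_0B),\qquad
G_t(U,B(z))\le(r+1)G_{t+r}(U,B)\quad\text{for }z\in\T .
\]
\end{lemma}

\begin{proof}
By the Cauchy--Binet formula, $\det G_t(U,B(z))$ is a sum of squared moduli of polynomials in $z$. Its logarithm is thus subharmonic or identically $-\infty$, which gives the first claim. The second follows from $\|B(z)x\|^2\le\sum_s\|BU^sx\|^2$.
\end{proof}

From now on, we work under the hypotheses of Proposition \ref{P}. Set
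\[
\epsilon=(k/m)^{1/3},\qquad L=k/\epsilon .
\]
Taking $c_q$ large makes $\epsilon$ as small as needed, so that $L\ge2k$. Since $m\le k^2$, we have $\log m\le k$ and $\log m\le3\epsilon k$.

\begin{lemma}\label{L3}
There is an invertible contraction $R_0$ on $Y$ with $k\ell(R_0)\le4\epsilon Nk$ such that the maps $B_j=R_0C_j$ satisfy $h_k(U_j,B_j)\ge-3Nk$ and
\begin{equation}\label{stable}
h_m(U_q,RB_q)\ge h_m(U_q,B_q)-L\ell(R)
\end{equation}
for every invertible contraction $R$.
\end{lemma}

\begin{proof}
Consider $\Theta(R)=h_m(U_q,RC_q)+L\ell(R)$ on the invertible contractions. We have $\Theta(I)\le N\log m\le Nk$. By \eqref{one} and Lemma \ref{L1}(a), $\Theta(R)\ge-Nk+(L-k)\ell(R)$. The sublevel sets of $\ell$ are compact, so $\Theta$ has a minimizer $R_0$, and $\ell(R_0)\le4Nk/L=4\epsilon N$. Inequality \eqref{stable} is $\Theta(RR_0)\ge\Theta(R_0)$. Finally, Lemma \ref{L1}(a) gives $h_k(U_j,B_j)\ge-Nk-k\ell(R_0)\ge-3Nk$.
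\end{proof}

Let $\mathbf U_i=\zeta_1U_1\oplus\dots\oplus\zeta_iU_i$, $\mathbf B_i=(B_1,\dots,B_i)$ and $k_i=(2^i-1)k$. Note that
\begin{equation}\label{up}
h_t(\mathbf U_i,\mathbf B_i)\le qN\log(qt).
\end{equation}

\begin{lemma}\label{L4}
For $1\le i\le q$, we have $\int_{\T^i}h_{k_i}(\mathbf U_i,\mathbf B_i)\,d\zeta\ge-cNk$.
\end{lemma}

\begin{proof}
The case $i=1$ is contained in Lemma \ref{L3}. Assume the claim for some $i<q$. Then $h:=h_{k_i}(\mathbf U_i,\mathbf B_i)$ is finite for almost every $(\zeta_1,\dots,\zeta_i)$. Fix such a point, and apply Lemma \ref{L1}(c) to $(\mathbf U_i,\mathbf B_i)$ with $r=2k_i$. By Lemma \ref{L1}(b) and \eqref{up},
\[
k\ell(Q_0)\le qN\log(qr)-h .
\]

On $Y^{r+k}$, consider the map
\[
(\mathsf y_t)\longmapsto\Big((\mathsf y_t)_{0\le t<r},\ \big(\textstyle\sum_sQ_s\mathsf y_{t+s}\big)_{0\le t<k}\Big),
\]
whose squared norm is at most $r+2$. Compose it with the output map $(\mathbf B_{i+1}\mathbf U_{i+1}^t)_{0\le t<r+k}$. Since $\sum_sQ_s\mathbf B_i\mathbf U_i^s=0$, the result is block triangular. Its diagonal blocks are $(\mathbf B_i\mathbf U_i^t)_{t<r}$ and $(\zeta_{i+1}^tB_{i+1}(\zeta_{i+1})U_{i+1}^t)_{t<k}$, in the notation of Lemma \ref{L2}.

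By Schur complementation, the Gram determinant of a block triangular map is at least the product of those of its diagonal blocks. As $r+k=k_{i+1}$, we obtain
\[
h_{k_{i+1}}(\mathbf U_{i+1},\mathbf B_{i+1})\ge h+h_k\big(U_{i+1},B_{i+1}(\zeta_{i+1})\big)-qN\log(r+2).
\]
By Lemmas \ref{L2}, \ref{L1}(a) and \ref{L3}, the mean of the middle term over $\zeta_{i+1}$ is at least $-3Nk-k\ell(Q_0)$. The mean of the left side over $\zeta_{i+1}$ is therefore at least $2h-cNk$. Integrating in the other variables completes the induction.
\end{proof}

\begin{lemma}\label{L5}
For $\zeta$ outside a set of measure at most $c\epsilon Nk/m^2$, the following holds for all $x_1,\dots,x_q$ and all $K\ge5m$. If $\|g_t\|\le e^{-K}$ for $0\le t\le3m$, then there is a polynomial $P$ of degree less than $m$, whose coefficient vector has Euclidean norm one, such that $\|P(U_q)x_q\|\le e^{-K/2}$.
\end{lemma}

\begin{proof}
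\textbf{Step 1: the exceptional set.} Let $r=\lceil\epsilon m\rceil$. Since $\epsilon m=k/\epsilon^2$, we have $2k_{q-1}\le r<m$ and $L/r\le\epsilon$. For almost every $\zeta'=(\zeta_1,\dots,\zeta_{q-1})$, Lemma \ref{L1}(c) applies to $(\mathbf U_{q-1},\mathbf B_{q-1})$ with this $r$. The resulting $Q_s$ depend measurably on $\zeta'$ and do not depend on $\zeta_q$. Lemmas \ref{L1}(b) and \ref{L4}, with \eqref{up}, give
\[
\int\ell(Q_0)\,d\zeta'\le cNk/r .
\]

Write $U=U_q$ and $B=B_q$, and put
\[
G=G_m(U,B(\zeta_q)),\qquad G'=(r+1)G_{m+r}(U,B),\qquad\mathcal D(\zeta)=\log\det G'-\log\det G .
\]
Lemma \ref{L2} gives $G\le G'$, so $\mathcal D\ge0$. Together with \eqref{stable}, it also gives
\[
\int\mathcal D\,d\zeta\le N\log(r+1)+h_{m+r}(U,B)-h_m(U,B)+L\int\ell(Q_0)\,d\zeta' .
\]
We have $h_m(U,B)-h_k(U,B)\le4Nk$. By Lemma \ref{L1}(b), the difference $h_{m+r}-h_m$ is then at most $4Nkr/(m-k)$. Hence $\int\mathcal D\,d\zeta\le c\epsilon Nk$. By Markov's inequality and Lemma \ref{L3},
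\begin{equation}\label{good}
\mathcal D(\zeta)+k\ell(R_0)\le m^2
\end{equation}
outside a set of measure at most $c\epsilon Nk/m^2$.

\textbf{Step 2: many small eigenvalues.} Assume \eqref{good}, and suppose that no polynomial $P$ as in the statement exists. Then the map $W\mathsf c=\sum_{l<m}\mathsf c_lU^lx_q$ satisfies $\|W\mathsf c\|\ge e^{-K/2}|\mathsf c|$ on $\mathbb C^m$. The $Q_s$ annihilate the first $q-1$ components, so for $0\le t\le2m$,
\[
\|B(\zeta_q)U^tx_q\|=\Big\|\sum_sQ_sR_0g_{t+s}\Big\|\le\sqrt m\,e^{-K}.
\]
It follows that
\[
\langle GW\mathsf c,W\mathsf c\rangle\le m^3e^{-2K}|\mathsf c|^2\le m^3e^{-K}\|W\mathsf c\|^2 .
\]
Thus the $m$ smallest eigenvalues of $G$ are at most $m^3e^{-K}$.

On the other hand, $G'\ge G_k(U,R_0C_q)$. Apply Lemma \ref{L1}(a) and \eqref{one} on the span of the first $m$ eigenvectors of $G'$. This shows that the product of the $m$ smallest eigenvalues of $G'$ is at least $e^{-km-k\ell(R_0)}$. Each remaining eigenvalue of $G$ is at most the corresponding eigenvalue of $G'$. Therefore
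\[
\mathcal D(\zeta)+k\ell(R_0)\ge m(K-k-3\log m)>m^2,
\]
which contradicts \eqref{good}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P}]
Lemma \ref{L5} applies with any index in place of $q$, and we discard the $q$ exceptional sets. Put $V_j=\zeta_jU_j$ and $\delta=1/(mN^2)$. We also discard the $\zeta$ for which the spectra of two different $V_j$ come within distance $2\delta$. These form a set of measure at most $cN^2\delta=c/m$. Since $\epsilon k/m^2=k^{4/3}m^{-7/3}$, the total measure is as claimed.

After renumbering and scaling, $\max_j\|x_j\|=\|x_1\|=1$. Suppose that $\|g_t\|\le e^{-K}$ for $0\le t\le2qm$, with $K\ge5m$. It suffices to show that $K\le cm\log(Nm)$.

For $j\ge2$, Lemma \ref{L5} gives a polynomial $P_j$ of degree less than $m$, with unit coefficient vector, such that $\|P_j(V_j)x_j\|\le e^{-K/2}$. Write $P_j=\mathsf a\prod_l(z-z_l)$. Then $|\mathsf a|\prod_l\max(1,|z_l|)\ge2^{-m}$. Let $\Phi_j$ be the monic factor of $P_j$ formed by the roots at distance less than $\delta$ from the spectrum of $V_j$. These roots have modulus at most $2$. Every other root satisfies $|z-z_l|\ge\frac\delta2\max(1,|z_l|)$ for $z$ in that spectrum. Hence $|P_j/\Phi_j|\ge(\delta/4)^m$ there, and
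\[
\|\Phi_j(V_j)x_j\|\le(4/\delta)^me^{-K/2}.
\]

Let $\Psi=\prod_{j\ge2}\Phi_j=\sum_s\Psi_sz^s$. Its degree is at most $(q-1)m$. The sum of the moduli of the coefficients of $\Psi$, or of any $\Psi/\Phi_j$, is at most $3^{qm}$. Since $\sum_s\Psi_sg_{t+s}=\sum_jC_jV_j^t\Psi(V_j)x_j$, we get
\[
\|C_1V_1^t\Psi(V_1)x_1\|\le q\,3^{qm}(4/\delta)^me^{-K/2},\qquad0\le t<k .
\]
On the spectrum of $V_1$ we have $|\Psi|\ge\delta^{qm}$. So \eqref{one} yields
\[
\delta^{qm}\le\sqrt k\,e^{k/2}\,q\,3^{qm}(4/\delta)^me^{-K/2},
\]
and thus $K\le cm\log(Nm)$.
\end{proof}

\subsection{A Spectral Inequality}
We return to the setting of Theorem \ref{T2}. Fix $\varrho>1$, restrict $d$ to $[1/\varrho,\varrho]^q$, and fix exponents
\begin{equation}\label{theta}
\frac{3n+4}{14}<\theta_1<\theta_2<\theta<1 .
\end{equation}
This is possible because $n\le3$. Note that $\theta_1>1/2$. Constants $c$ may now depend on $q$, $\varrho$, these exponents and the pairs $(A_j,\mathcal C_j)$. Put
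\[
\bA=\bigoplus_jd_jA_j,\qquad\bC x=\sum_j\mathcal C_jx_j .
\]
For $\Lambda\in\{2,4,8,\dots\}$, let $X_j=X_j(\Lambda)$ be the spectral subspace of $A_j$ for the interval $[\Lambda/(8\varrho),8\varrho\Lambda]$, and let $m=\lceil\Lambda^{\theta_1}\rceil$.

\begin{lemma}\label{L6}
For almost every $d$, the spectra of the $d_jA_j$ are pairwise disjoint and, for all sufficiently large dyadic $\Lambda$,
\begin{equation}\label{band}
\|x\|\le e^{cm\log\Lambda}\max_{|\xi|\le qm}\|\bC\bA^{i\xi}x\|,\qquad x\in\textstyle\bigoplus_jX_j(\Lambda).
\end{equation}
\end{lemma}

\begin{proof}
The first claim excludes countably many hyperplanes. For the second, let $\eta=1/(4\log(8\varrho))$ and $U_j=(A_j/\Lambda)^{i\eta}$ on $X_j$. The spectrum of $U_j$ lies in $|z-1|\le1/4$. Let $C_j=\mathcal C_j|_{X_j}/(c\Lambda)$, with $c$ chosen so that all $C_j$ are contractions. We replace $Y$ by the span of their ranges.

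We first verify \eqref{one}. By (H2) with $T=\Lambda^{-1/2}$,
\[
\|x\|\le e^{c\sqrt\Lambda}\sup_{0\le t\le T}\|C_je^{-tA_j}x\|,\qquad x\in X_j .
\]
Here $e^{-tA_j}=f_t(U_j)$, where $f_t(z)=\exp(-t\Lambda z^{-i/\eta})$. For $t\le T$, this function is holomorphic and bounded by $e^{c\sqrt\Lambda}$ on $|z-1|\le1/2$. Its $l$-th Taylor coefficient at $1$ is thus at most $2^le^{c\sqrt\Lambda}$. Splitting the Taylor series at $l=l_0$ gives
\[
\|x\|\le e^{c\sqrt\Lambda}\Big(4^{l_0}\max_{0\le s<l_0}\|C_jU_j^sx\|+2^{1-l_0}\|x\|\Big).
\]
If $l_0$ is a large multiple of $\sqrt\Lambda$, the last term is absorbed. Hence \eqref{one} holds with $k=\lceil c\sqrt\Lambda\rceil$.

Now apply Proposition \ref{P} with $N\le c\Lambda^{n/2}$. The condition $c_qk\le m\le k^2$ holds for large $\Lambda$. The exceptional set has measure at most
\[
c\big(\Lambda^{\frac n2+\frac23-\frac73\theta_1}+\Lambda^{-\theta_1}\big),
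\]
which is summable over dyadic $\Lambda$ by \eqref{theta}. The map $d\mapsto\zeta=(d_j^{i\eta})_j$ is a diffeomorphism of $[1/\varrho,\varrho]^q$ onto its image in $\T^q$. By the Borel--Cantelli lemma, almost every $d$ is exceptional for only finitely many $\Lambda$. Finally, $\zeta_j^tU_j^t=(d_jA_j/\Lambda)^{i\eta t}$ and $2\eta\le1$, which gives \eqref{band}.
\end{proof}

Fix such a $d$. Let $\Pi_M$ be the spectral projector of $\bA$ for $(0,M]$.

\begin{lemma}\label{L7}
For all sufficiently large $M$ and all $x=\Pi_Mx$,
\[
\|x\|\le e^{M^\theta}\|\bC e^{-t\bA}x\|_{L^2(0,\tau;Y)},\qquad\text{where }\tau=M^{\theta_2-1}.
\]
\end{lemma}

\begin{proof}
Suppose that the inequality fails along a sequence $M\to\infty$, for vectors $x=x(M)$. Write $x=\sum_\omega x^\omega$, where $\omega$ runs over the distinct eigenvalues of $\bA$. Normalize so that $\max_\omega\omega^3\|x^\omega\|=1$, and let the maximum be attained at $\omega_0\le M$. By (H1), $\sum_\omega\omega^{-2}<\infty$. Hence
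\begin{equation}\label{sum}
\|x\|+\sum_\omega\|\bC x^\omega\|\le c .
\end{equation}

\textbf{Step 1: propagation of smallness.} The function
\[
F(t)=\int_0^t\bC e^{-t'\bA}x\,dt'=\sum_\omega\frac{1-e^{-\omega t}}\omega\,\bC x^\omega
\]
is entire. It is bounded by $c$ for $\Re t\ge0$, and by $ce^{-M^\theta}$ on $[0,\tau]$. The map $t\mapsto\sqrt{t^2-\tau^2}$ sends the right half-plane slit along $(0,\tau]$ onto the right half-plane, and the slit onto $(-i\tau,i\tau)$. So, if $|t|\ge2\tau$ and $|\arg t|\le\pi/6$, the slit has harmonic measure at least $\tau/(c|t|)$ at $t$. For such $t$, the two-constants theorem gives
\begin{equation}\label{two}
\|F(t)\|\le c\,e^{-2E/|t|},\qquad E=c^{-1}M^{\theta+\theta_2-1}\to\infty .
\end{equation}

\textbf{Step 2: $\omega_0$ tends to infinity.} Otherwise, along a subsequence, $\omega_0$ is constant and each $x^\omega$ converges, since the eigenspaces are finite-dimensional. By \eqref{two} and dominated convergence, the limiting series for $F$ vanishes on $(0,\infty)$. By uniqueness of Dirichlet series, the limit of $x^{\omega_0}$ lies in the kernel of $\bC$. This limit is nonzero. It is an eigenvector of a single $A_j$, because the spectra are disjoint. This contradicts (H2).

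\textbf{Step 3: filtering near $\omega_0$.} Put
\[
s=\lceil4\omega_0^{\theta_2}\rceil,\qquad t_0=s/\omega_0\ge4\tau,\qquad f(\omega)=(\omega/\omega_0)^se^{s-\omega t_0}.
\]
For $t\ge t_0$, Cauchy's estimate on the disc of center $t$ and radius $t/2$ gives, by \eqref{two},
\[
\|F^{(s+2)}(t)\|\le c\,(s+2)!\,(2/t)^{s+2}e^{-E/t}.
\]
For real $\xi$, we have $\int_0^\infty t^{-i\xi}e^{-\omega t}dt=\Gamma(1-i\xi)\omega^{i\xi-1}$. Therefore
\[
\bC\bA^{i\xi}f(\bA)x=\frac{(-1)^{s+1}(e/\omega_0)^s}{\Gamma(1-i\xi)}\int_0^\infty t^{-i\xi}F^{(s+2)}(t_0+t)\,dt .
\]
Now $|\Gamma(1-i\xi)|^2=\pi\xi/\sinh\pi\xi\ge e^{-\pi|\xi|}$, and $\int_0^\infty t^{-s-2}e^{-E/t}dt=s!\,E^{-s-1}$. Thus, for large $M$,
\begin{equation}\label{filt}
\|\bC\bA^{i\xi}f(\bA)x\|\le e^{\pi|\xi|/2}\Big(\frac{cs^2}{\omega_0E}\Big)^s\le e^{\pi|\xi|/2-s}.
\end{equation}
The last inequality holds because $s^2/\omega_0\le cM^{2\theta_2-1}=o(E)$.

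\textbf{Step 4: the contradiction.} Choose a dyadic $\Lambda$ with $\Lambda\le\omega_0<2\Lambda$. Let $\tilde x$ be the orthogonal projection of $f(\bA)x$ on $\bigoplus_jX_j(\Lambda)$. It contains the component $x^{\omega_0}$ unchanged, so $\|\tilde x\|\ge\omega_0^{-3}$. Every discarded eigenvalue satisfies $\omega/\omega_0\notin[1/8,4]$, and hence
\[
f(\omega)=\exp\big(-s(\omega/\omega_0-1-\log(\omega/\omega_0))\big)\le e^{-s}.
\]
By \eqref{sum} and \eqref{filt}, $\|\bC\bA^{i\xi}\tilde x\|\le(e^{\pi|\xi|/2}+c)e^{-s}$. Then \eqref{band} gives
\[
\omega_0^{-3}\le e^{cm\log\Lambda-s}.
\]
This is impossible for large $\omega_0$, since $m\le c\omega_0^{\theta_1}$, $s\ge\omega_0^{\theta_2}$ and $\theta_1<\theta_2$.
\end{proof}

\subsection{Null Controllability}

\begin{proof}[Proof of Theorem \ref{T2}]
Write $S(t)=e^{-t\bA}$ and $T_M=5M^{\theta-1}\ge\tau$. For large $M$ and $t\ge T_M$,
\[
\|\bC S(t)(I-\Pi_M)x\|\le cMe^{-5M^\theta}\|x\| .
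\]
Applying Lemma \ref{L7} to $\Pi_MS(T_M)x$, we obtain for large $M$
\begin{equation}\label{step}
\|S(2T_M)x\|\le e^{M^\theta}\|\bC S(\cdot)x\|_{L^2(0,2T_M)}+e^{-3M^\theta}\|x\| .
\end{equation}
For large $M_0$, define $M_l$ by $M_l^\theta=2^lM_0^\theta$, and put $t_l=2\sum_{i\ge l}T_{M_i}$. Apply \eqref{step} to $S(t_{l+1})x$ with $M=M_l$. This gives
\[
e^{-2M_l^\theta}\|S(t_l)x\|-e^{-2M_{l+1}^\theta}\|S(t_{l+1})x\|\le e^{-M_l^\theta}\|\bC S(\cdot)x\|_{L^2(0,t_0)} .
\]
Summing over $l\ge0$ yields
\[
\|S(t_0)x\|\le e^{2M_0^\theta}\|\bC S(\cdot)x\|_{L^2(0,t_0)} .
\]
Since $t_0$ is a constant multiple of $M_0^{\theta-1}$, this is \eqref{sim} with $\kappa=\theta/(1-\theta)$ for small $T$. Larger $T$ follow because $S$ is a contraction semigroup. To conclude, let $\varrho\to\infty$ and $\theta\downarrow(3n+4)/14$ along sequences. The limiting value of $\kappa$ is $\kappa_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
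Take $(A_j,\mathcal C_j)=(A,\mathcal C)$ for all $j$. Let $\mathcal N$ be the set of $d$ for which the conclusion of Theorem \ref{T2} fails. It is a null set, and rescaling time shows that it is a cone. It contains every $d$ with two equal entries, as one sees by taking $x_i=-x_j$.

Let $d\notin\mathcal N$. The triangular matrix $\lambda\mathsf D-\mathsf A^\top$ has the simple eigenvalues $\lambda d_j$. Back substitution gives a basis of eigenvectors $e_j(\lambda)$ whose entries are polynomials in $1/\lambda$ of degree less than $q$. Put $\beta_j(\lambda)=\mathsf b^\top\mathsf De_j(\lambda)$. By the Hautus test, \eqref{Kal} means that no $\beta_j$ vanishes on the spectrum of $A$.

If $\beta_j(\lambda)=0$ and $A\varphi=\lambda\varphi$ with $\varphi\ne0$, then $z=e^{-d_j\lambda t}e_j(\lambda)\varphi$ violates \eqref{dual}. This proves the necessity of \eqref{Kal}.

If \eqref{Kal} holds, then $|\beta_j(\lambda)|\ge c^{-1}\lambda^{1-q}$ on the spectrum of $A$. By density, it suffices to prove \eqref{dual} for finite sums
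\[
z(t)=\sum_{j,\lambda}e^{-d_j\lambda t}e_j(\lambda)\varphi_{j,\lambda},\qquad\varphi_{j,\lambda}\in\ker(A-\lambda).
\]
Put $x_j=\sum_\lambda\beta_j(\lambda)\varphi_{j,\lambda}$. The observation of $z$ is $\sum_j\mathcal Ce^{-td_jA}x_j$. For $T\le1$,
\[
\|z(T)\|_{H^1_0}\le c\sum_j\|A^{q-1/2}e^{-Td_jA}x_j\|\le cT^{-q}\sum_j\|e^{-Td_jA/2}x_j\| .
\]
Now \eqref{sim}, at time $T/2$, gives \eqref{dual} with $C_T=Ce^{C/T^\kappa}$. For $T>1$, control on $(0,1)$ and extend by zero.
\end{proof}

\section{Stability results for the system \eqref{EP}}\label{S3}

\subsection{Well-Posedness}
Let $\mathcal V$ be the space of $W=(v,p,y)\in H^1(\Omega)^2\times H^1(\Omega_e)$ such that $v=y$ on $\partial\Omega$, $y=0$ on $\partial\mathcal O$, and $\int_\Omega p=0$. By Poincar\'e's inequality, the form
\[
\int_\Omega\big((\alpha-\gamma^2\beta)|\nabla v|^2+\beta|\gamma\nabla v-\nabla p|^2\big)+c_e\int_{\Omega_e}|\nabla y|^2
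\]
defines an equivalent squared norm on $\mathcal V$. Let $\mathcal V_0$ be the closure of $\mathcal V$ in $L^2$, with weights $\rho,\mu,1$. In the energy space $\mathcal V\times\mathcal V_0$, the weak form of \eqref{EP} is $U_t=\mathcal AU$, where $U=(W,W_t)$. By the Lax--Milgram theorem, $\mathcal A$ is invertible with compact inverse. Moreover,
\begin{equation}\label{diss}
\Re\langle\mathcal AU,U\rangle=-\int_{\Omega_e}a|y^1|^2,
\end{equation}
where $y^1$ is the elastic velocity. Hence $\mathcal A$ generates a contraction semigroup.

\subsection{Polynomial Stability}
Let $\varkappa_j^2$ be the positive Neumann eigenvalues of $-\Delta$ in $\Omega$, with $\varkappa_j>0$.

\begin{lemma}\label{gap}
For almost every $\sigma>1$ and every $\varepsilon>0$, there is $c>0$ such that $|\sigma\varkappa_j-\varkappa_l|\ge c\,\varkappa_j^{1-2n-\varepsilon}$ for all $j,l$.
\end{lemma}

\begin{proof}
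Restrict $\sigma$ to a bounded interval. By Weyl's law, for each $j$ only $O(\varkappa_j^n)$ indices $l$ can violate the inequality with $c=1$. Together they exclude a set of $\sigma$ of measure $O(\varkappa_j^{-n-\varepsilon})$, which is summable in $j$. Apply the Borel--Cantelli lemma along a sequence $\varepsilon\to0$, and discard the quotients $\varkappa_l/\varkappa_j$.
\end{proof}

For $\lambda\ge1$, put $\|\phi\|_\lambda=\|\phi\|_{H^2}+\lambda^2\|\phi\|_{L^2}$. Unlabelled norms of scalar functions are $L^2$ norms.

\begin{lemma}\label{trace}
Let $G$ be $\Omega$ or $\Omega_e$. If $z\in H^1(G)$, $\Delta z\in L^2(G)$ and $\phi\in H^2(\Omega)$, then
\[
\Big|\int_{\partial\Omega}z\,\partial_\nu\phi\Big|+|\langle\partial_\nu z,\phi\rangle_{\partial\Omega}|\le c\big(\|z\|+\lambda^{-2}\|\Delta z\|\big)\|\phi\|_\lambda .
\]
\end{lemma}

\begin{proof}
Use collar coordinates, with $s$ the distance to $\partial\Omega$, and a fixed cut-off $\chi(s)$ equal to one near $s=0$. Regard
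\[
\chi(s)\big(2\phi(\cdot,s)-\phi(\cdot,2s)\big)\quad\text{and}\quad\chi(s)\big(\phi(\cdot,2s)-\phi(\cdot,s)\big)
\]
as functions on $G$. Their Cauchy data on $\partial\Omega$ are $(\phi,0)$ and $(0,\pm\partial_\nu\phi)$, and their norms $\|\cdot\|_\lambda$ are at most $c\|\phi\|_\lambda$. Apply Green's formula in $G$ to $z$ and each of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Assume that $\sigma=\sigma_+/\sigma_-$ satisfies Lemma \ref{gap}. Let $(i\lambda-\mathcal A)U=\mathcal F$ with $\lambda\ge1$, and put $\vartheta=\|y\|+\lambda^{-1}\|\mathcal F\|$. By \eqref{diss} and the equation for $y$,
\begin{equation}\label{small}
\lambda\vartheta\le c\big(\|\mathcal F\|^{1/2}\|U\|^{1/2}+\|\mathcal F\|\big),\qquad\|\Delta y\|\le c\lambda^2\vartheta .
\end{equation}
Since $\gamma\ne0$, the eigenvectors $e_\pm$ of $\mathsf K^{-1}\mathsf M$ can be normalized to have first entry one. Write $w=\psi_+e_++\psi_-e_-$. Then
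\[
\Delta\psi_\pm+\sigma_\pm^2\lambda^2\psi_\pm=f_\pm,\qquad\|f_\pm\|\le c\lambda^2\vartheta .
\]
On $\partial\Omega$, we have $\psi_++\psi_-=y$, and each $\partial_\nu\psi_\pm$ is a constant multiple of $\partial_\nu y$.

By Lemma \ref{gap}, one of the two numbers $\sigma_\pm\lambda$ is at distance at least $\delta=c^{-1}\lambda^{1-2n-\varepsilon}$ from $\{0\}\cup\{\varkappa_j\}$. Say that it is $\sigma_-\lambda$; the other case is symmetric. Solve $\Delta\phi+\sigma_-^2\lambda^2\phi=\overline{\psi_-}$ with $\partial_\nu\phi=0$. Then $\|\phi\|_\lambda\le c\lambda\delta^{-1}\|\psi_-\|$. Green's formula and Lemma \ref{trace} give
\[
\|\psi_-\|^2=\int_\Omega f_-\phi-\langle\partial_\nu\psi_-,\phi\rangle\le c\vartheta\|\phi\|_\lambda,
\]
so $\|\psi_-\|\le c\lambda\delta^{-1}\vartheta$.

Next, let $\phi$ be the outgoing solution in $\R^n$ of $\Delta\phi+\sigma_+^2\lambda^2\phi=1_\Omega\overline{\psi_+}$. The free resolvent has norm $O(1/\lambda)$ between $L^2$ spaces on bounded sets \cite{Ag}. With interior regularity, this gives $\|\phi\|_\lambda\le c\lambda\|\psi_+\|$ on $\Omega$. By Lemma \ref{trace} again,
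\[
\|\psi_+\|^2=\int_\Omega f_+\phi-\langle\partial_\nu\psi_+,\phi\rangle+\int_{\partial\Omega}(y-\psi_-)\partial_\nu\phi\le c(\vartheta+\|\psi_-\|)\|\phi\|_\lambda .
\]
Hence $\|W\|_{L^2}\le c\lambda^2\delta^{-1}\vartheta$. Testing the resolvent equation with $W$ gives $\|U\|\le c(\lambda\|W\|_{L^2}+\|\mathcal F\|)$. Combining these bounds with \eqref{small}, we obtain
\[
\|U\|\le c\lambda^4\delta^{-2}\|\mathcal F\|\le c\lambda^{4n+2+2\varepsilon}\|\mathcal F\| .
\]

For any fixed $\lambda>0$, the numbers $\sigma_\pm\lambda$ are not both Neumann frequencies. The same argument with $\mathcal F=0$ then gives $U=0$. Negative $\lambda$ follow by conjugation. Thus $i\R$ lies in the resolvent set of $\mathcal A$. By the Borichev--Tomilov theorem \cite{BT}, a resolvent bound $O(|\lambda|^\ell)$ for such a contraction semigroup implies $\|e^{t\mathcal A}\mathcal A^{-1}\|=O(t^{-1/\ell})$. We take $\ell=4n+2+2\varepsilon$.
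\end{proof}

\section{Illustration of the exceptional set}\label{S4}

The null set in Theorem \ref{T1} cannot be removed, even when the whole boundary is controlled. The mechanism is the condensation of eigenvalues known in one dimension \cite{ABGT}.

\begin{proposition}\label{ball}
Let $\Omega$ be the unit ball, $\Gamma_0=\partial\Omega$, $q=2$, $\mathsf A=0$ and $\mathsf b=(1,1)^\top$. For a dense $G_\delta$ set of ratios $d_1/d_2$, system \eqref{D} is not null controllable in any time.
\end{proposition}

\begin{proof}
Let $\varphi_j$ be the radial Dirichlet eigenfunctions, normalized by $\partial_\nu\varphi_j=1$. Their eigenvalues satisfy $\lambda_j\sim\pi^2j^2$, and Rellich's identity gives $\|\nabla\varphi_j\|^2=|\partial\Omega|/2$. For each $J$, the quotients $\lambda_l/\lambda_j$ with $j\ge J$ are dense in $(0,\infty)$. Hence the ratios for which
\[
|(d_1/d_2)\lambda_j-\lambda_l|<e^{-\lambda_j^2}
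\]
holds for pairs $(j,l)$ with $j$ arbitrarily large form a dense $G_\delta$. For these pairs, take
\[
z=\big(d_1^{-1}e^{-d_1\lambda_jt}\varphi_j,\ -d_2^{-1}e^{-d_2\lambda_lt}\varphi_l\big).
\]
Its observation is $O(e^{-\lambda_j^2})$, while $\|z(T)\|_{H^1_0}\ge c^{-1}e^{-d_1\lambda_jT}$. So \eqref{dual} fails for every $T$.
\end{proof}

We now give two mechanical applications of Theorem \ref{T1}, both for $n\le3$ and arbitrary $\Omega$ and $\Gamma_0$.

\emph{The overdamped piezoelectric body.} Add friction and Ohmic losses to \eqref{piezo}, and neglect inertia. This gives $\mathsf Rw_t=\mathsf K\Delta w$, with $\mathsf R$ positive and diagonal. Impose $v=u1_{\Gamma_0}$ and $p=0$ on $\partial\Omega$. The matrix $\mathsf R^{-1}\mathsf K$ has two distinct positive eigenvalues. The vector $(1,0)^\top$ is not an eigenvector, since $\gamma\ne0$. Diagonalization therefore gives \eqref{D} with $\mathsf A=0$ and \eqref{Kal}. For almost every ratio of these eigenvalues, one mechanical actuator brings both the displacement and the charge to zero in any time.

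\emph{The overdamped hinged plate.} Consider $w_{tt}+\Delta^2w-\varsigma\Delta w_t=0$ for a scalar $w$, with $w=0$ and $\Delta w=u1_{\Gamma_0}$ on $\partial\Omega$. The case of a beam is studied in \cite{AE}. For $\varsigma>2$, let $d_1>d_2>0$ satisfy $d_1+d_2=\varsigma$ and $d_1d_2=1$. Then $y=(w_t-d_2\Delta w,\ w_t-d_1\Delta w)$ solves \eqref{D} with $\mathsf A=0$ and $\mathsf b=-(d_2,d_1)^\top$. For almost every $\varsigma>2$, the plate is thus null controllable in $H_0^1\times H^{-1}$, in any time, by the single boundary control $u$.

\section{Conclusions and open problems}

On an interval, one scalar boundary channel suffices for almost all speeds. We have shown that this remains true for null controllability of \eqref{D} in every smooth domain of dimension two or three. It also remains true for polynomial stability of \eqref{EP} in every dimension. Four questions are left open.
\begin{enumerate}
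\item Does Theorem \ref{T1} hold for $n\ge4$? Our proof needs $(3n+4)/14<1$ in \eqref{theta}.
\item Does it hold for every constant coupling matrix? We use that the eigenvalues of $\lambda\mathsf D-\mathsf A$ are exactly $\lambda d_j$.
\item Can an admissible ratio be exhibited in a given domain? The set $\mathcal N$ comes from the Borel--Cantelli lemma and is not explicit.
\item What are the optimal control cost and the optimal decay rate? We do not claim that $\kappa_n$ or the exponent in Theorem \ref{T3} is sharp.
\end{enumerate}

\end{document}
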